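\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\def\bZ{{\mathbb Z}}
\def\one{{\mathbf 1}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Shake sliceness and sliceness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In high dimensions a sphere which meets a disk algebraically once can be made to meet it geometrically once. In the simplest 4-manifolds, what might survive of this is the assertion that $0$-shake slice knots are slice. The assertion makes sense for knots and links in the boundary of any contractible 4-manifold, and we show that in this generality it is false. We construct a knot in the boundary of a Mazur manifold which has the $0$-trace of the square knot but is not smoothly slice in any contractible 4-manifold, and links which have the $0$-trace of the unlink but are not even topologically slice in any contractible 4-manifold. All of these are slice in homology balls. The topological obstruction comes from proving that every unitary representation of a finitely generated free group extends along every 2-connected homomorphism to a finitely presented group. As a corollary we show that the homology closure of a free group differs from Levine's algebraic closure. The case of the 4-ball remains open.
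\end{abstract}

\maketitle

\section{Introduction}

In a simply connected manifold of dimension at least six, a middle dimensional sphere which meets a properly embedded disk algebraically once can be moved to meet it in a single point. In dimension four one can still ask whether the existence of the first kind of sphere implies the existence of the second. The basic test case is the $0$-trace $X_0(K)$, the union of the 4-ball and a $0$-framed 2-handle attached along a knot $K$, and the disk is the cocore of the handle. The knot is called \emph{$0$-shake slice} if a generator of $H_2(X_0(K))$ is represented by a smoothly embedded sphere. It is slice exactly when some such sphere meets the cocore in one point.

For nonzero framings, shake slice knots which are not slice have been known since \cite{Akb77,Lic79}; see \cite{CR16,FMNOPR21,RW24} for more recent work. For framing zero, Piccirillo \cite{Pic19} showed that the minimal genus of a surface generating $H_2(X_0(K))$ can be smaller than the slice genus of $K$. Her work leaves open whether a $0$-shake slice knot must be slice. Shake slice links were studied in \cite{Bos20}. There is also a weak version of the question for links, in which a single sphere is to represent the sum of the generators, and this was recently answered in the negative \cite{ZSL26}.

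Two difficulties stand in the way of a counterexample. The first is that a knot in $S^3$ with the $0$-trace of a slice knot is itself slice \cite{KM78}, which rules out the construction of \cite{Pic19}. The second is more serious. Surgery on a sphere generating $H_2(X_0(K))$ shows that a $0$-shake slice knot is slice in a homology ball; compare \cite{CFHH13,CR16}. An obstruction must therefore be able to tell a homology ball from a contractible manifold. In the smooth category gauge theory can do this for 3-manifolds \cite{Tau87,Dae20,NST24}. In the topological category there is nothing to detect for 3-manifolds, since every homology sphere bounds a contractible manifold \cite{Fre82}. Moreover Milnor's invariants, Casson--Gordon invariants \cite{CG86} and the obstructions of \cite{COT03} all vanish on knots and links which are slice in a homology ball.

We overcome both difficulties after allowing the 4-ball to be replaced by another contractible manifold. Let $C$ be a smooth contractible 4-manifold and let $L\subset\partial C$ be a link with vanishing linking numbers. Write $X_0(C,L)$ for the result of attaching $0$-framed 2-handles to $C$ along $L$. The handles give a preferred basis of $H_2(X_0(C,L))$, and we say that $L$ is \emph{$0$-shake slice in $C$} if this basis is represented by disjoint smoothly embedded spheres. We say that $L$ is \emph{slice in} a 4-manifold $V$ with $\partial V=\partial C$ if its components bound disjoint disks in $V$.

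\begin{thm}\label{thm:links}
Let $Q$ be a residually finite perfect group which has a presentation with $m$ generators and $m$ relations. There are a smooth contractible 4-manifold $C$ and an $m$-component link $L\subset\partial C$ such that
\begin{enumerate}
\item $X_0(C,L)$ is diffeomorphic to $\natural^m S^2\times D^2$, and $L$ is $0$-shake slice in $C$;
\item $L$ is smoothly slice in a homology ball with fundamental group $Q$;
\item if $L$ is topologically slice in a homology ball $V$, then $Q$ is a subgroup of $\pi_1(V)$.
\end{enumerate}
\end{thm}

Taking for $Q$ the binary icosahedral group $\langle a,b\mid a^3=b^5=(ab)^2\rangle$ gives

\begin{cor}\label{cor:links}
There is a two component link which is $0$-shake slice in a smooth contractible 4-manifold but is not topologically slice in any contractible 4-manifold.
\end{cor}

To our knowledge this is the first example of a link which is slice in a homology ball but is not topologically slice in a contractible manifold. In the smooth category one component is enough.

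\begin{thm}\label{thm:knots}
There are a Mazur manifold $C$ and a knot $K\subset\partial C$ such that $X_0(C,K)$ is diffeomorphic to the $0$-trace of the square knot, but $K$ is not smoothly slice in any smooth contractible 4-manifold. In particular $K$ is $0$-shake slice in $C$ and not slice in $C$.
\end{thm}

We do not settle the original question, in which $C=B^4$. Our obstructions depend on a nontrivial quotient of $\pi_1(\partial C)$, so they say nothing when $\partial C=S^3$.

The examples come from weakening one hypothesis in Piccirillo's construction of knots with a common trace. The obstruction in Theorem \ref{thm:knots} is a theorem of Taubes \cite{Tau87}. The obstruction in Theorem \ref{thm:links} is the following purely group theoretic statement. Recall that a homomorphism is \emph{2-connected} if it induces an isomorphism on $H_1$ and a surjection on $H_2$.

\begin{thm}\label{thm:extend}
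Let $F$ be a finitely generated free group, $G$ a finitely presented group, and $f\colon F\to G$ a 2-connected homomorphism. Then for every $n$, every homomorphism $F\to U(n)$ factors through $f$.
\end{thm}

When $G$ is obtained from $F$ by adding equally many generators and relations, this is due to Gerstenhaber and Rothaus \cite{GR62}, whose theorem was brought into concordance by Gordon \cite{Gor81}. For representations with image a finite $p$-group it follows from Stallings' theorem \cite{Sta65}, and Levine \cite{Lev94} used representations of that kind to study link concordance. The group of a slice disk exterior may need more relations than the first result allows, and the representations we need have perfect image. We handle the extra relations by working on one component of the representation variety, where they hold automatically. Our use of the mod 2 fundamental class of a real algebraic set is borrowed from Agol's work on ribbon concordance \cite{Ago22}.

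Theorem \ref{thm:extend} also obstructs single knots, if we allow the fundamental group of the 4-manifold to be infinite cyclic. The definitions above apply unchanged to a null-homologous knot in the boundary of a homotopy circle.

\begin{thm}\label{thm:circle}
There are a smooth 4-manifold $C$ homotopy equivalent to $S^1$ and a knot $K\subset\partial C$ which is $0$-shake slice in $C$ but is not topologically slice in any 4-manifold homotopy equivalent to $S^1$.
\end{thm}

Taubes' theorem says that there is no smooth simply connected homology cobordism from the Poincar\'e sphere to itself. By \cite{Fre82} this has no topological counterpart for homology spheres. It does have one for links.

\begin{cor}\label{cor:self}
If $Q$ is nontrivial, then the link $L$ of Theorem \ref{thm:links} is not topologically concordant to any link, even to itself, in a simply connected homology cobordism.
\end{cor}

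Shake sliceness is closely tied to the injectivity of winding number one satellite operators \cite{CR16}. For knots in $S^3$, Cochran, Davis and Ray \cite{CDR14} proved injectivity up to concordance in a homotopy $S^3\times[0,1]$ when the meridian of the solid torus normally generates the group of $P(U)$. Without that hypothesis the question is open in $S^3$, and our knot shows that injectivity fails in homology spheres.

\begin{cor}\label{cor:sat}
Let $C$ and $K$ be as in Theorem \ref{thm:knots}. There is a winding number one pattern $P$ such that $P(U)$ is ribbon and $P(K)$ is smoothly slice in $C$.
\end{cor}

Finally, the difference between concordance and homology concordance has an algebraic model. Levine's algebraic closure \cite{Lev89} is adapted to the first, and Cha's homology closure \cite{Cha08} to the second. Levine's closure of a group is normally generated by the image of that group.

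\begin{cor}\label{cor:closure}
The homology closure of a free group $F$ of finite rank at least two is not normally generated by the image of $F$. In particular the natural map from Levine's closure of $F$ to the homology closure is not surjective.
\end{cor}

Throughout, manifolds are compact and oriented, and homology is integral unless we say otherwise. Topological disks and concordances are locally flat, so they have product neighborhoods \cite[Section 9.3]{FQ90}. A Mazur manifold is a contractible manifold with one handle of each index $0$, $1$ and $2$. We write $\cong$ for diffeomorphism and $\ncl{\ }$ for normal closure. Our reference for handle calculus is \cite{GS99}.

\section{Constructing links with the trace of a slice link}\label{sec:construct}

We start from the trace of a link in $S^3$ and decompose it in a second way, as a contractible manifold together with 2-handles. The point is that the belt circles of the new handles can lie in arbitrary homotopy classes, subject only to a homological condition.

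Let $J=J_1\cup\dots\cup J_m$ be a link in $S^3$ with vanishing linking numbers, and write $X_0(J)$ for $X_0(B^4,J)$. Let $w_1,\dots,w_m\in\pi_1(S^3\setminus J)$ be elements such that $w_i$ is homologous to the meridian $\mu_i$ of $J_i$.

\begin{thm}\label{thm:construct}
There are a contractible 4-manifold $C$, built from a 0-handle, $m$ 1-handles and $m$ 2-handles, a link $L\subset\partial C$ with vanishing linking numbers, and a diffeomorphism $X_0(C,L)\cong X_0(J)$. The diffeomorphism matches the preferred bases of $H_2$ and takes the meridian of the $i$th component of $L$ to a curve freely homotopic to $w_i$.
\end{thm}

\begin{proof}
Write each $w_i$ as a product of conjugates of the $\mu_j^{\pm1}$. For each factor choose a small meridional disk of the corresponding component of $J$. Place these disks so that along each $J_j$ one meets first the disks belonging to $w_1$, then those belonging to $w_2$, and so on.

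For each $i$ take a further small disk disjoint from $J$. Join it by bands to the meridional disks belonging to $w_i$, in the order of the factors, with each band following the corresponding conjugating path. A path which crosses a meridional disk can be pushed off the edge of that disk without crossing $J$, so we may take the bands disjoint from each other and from the interiors of the disks. After adding half twists to the bands to correct signs, we have disjoint embedded disks $\Delta_1,\dots,\Delta_m\subset S^3$ such that $\eta_i:=\partial\Delta_i$ represents $w_i$. The link $J$ meets $\Delta_i$ only at the centers of the meridional disks, with signs given by the exponents of the factors.

Push the interiors of the $\Delta_i$ into $B^4$ and let $C$ be their exterior in $X_0(J)$. Then $C$ has a handle diagram in which the unlink $\eta=\eta_1\cup\dots\cup\eta_m$ is dotted and $J$ is $0$-framed. Let $z_i$ be the generator of $\pi_1(S^3\setminus\eta)$ dual to $\Delta_i$. By our choice of order, $J_j$ represents
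\[
z_1^{e_{1j}}\cdots z_m^{e_{mj}},\qquad e_{ij}=\operatorname{lk}(\eta_i,J_j)=\delta_{ij}.
\]
That is, $J_j$ represents $z_j$. Hence $C$ is contractible.

The neighborhoods of the pushed in disks are 2-handles attached to $C$. Let $L$ be their attaching link. Their belt circles, which are the meridians of $L$, are the curves $\eta_i$. The intersection form of $X_0(J)$ vanishes, so the linking numbers and framings of $L$ are all zero, and $X_0(J)=X_0(C,L)$. The $j$th preferred generator of $H_2(X_0(J))$ meets the $i$th cocore algebraically $e_{ij}$ times, so the preferred bases agree.
\end{proof}

\begin{rmk}
When $m=1$, the trace is described by a dotted circle $\eta$ and two 2-handles, one along $J$ and one along a meridian of $\eta$. This is the kind of diagram used in \cite[Section 2]{Pic19}, where each of the 2-handles is required to cancel the 1-handle. Here the first cancels it only algebraically.
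\end{rmk}

\begin{prop}\label{prop:shake}
Suppose that $J$ bounds disjoint smooth disks in $B^4$ with exterior $W$. Then $L$ is $0$-shake slice in $C$, and $L$ is smoothly slice in a homology ball with fundamental group $\pi_1(W)/\ncl{w_1,\dots,w_m}$.
\end{prop}

\begin{proof}
The disks for $J$ and the cores of the handles of $X_0(J)$ form the required spheres. The boundary of $W$ is the $0$-surgery on $J$, which is also the $0$-surgery on $L$. Attach 2-handles to $W$ along the $\eta_i$, with the framings which undo the surgery on $L$. The result has boundary $\partial C$ and the stated fundamental group, and the cocores of the new handles are slice disks for $L$. It is a homology ball because the $\eta_i$ form a basis of $H_1(W)$ and $H_2(W)=H_3(W)=0$.
\end{proof}

\section{Representation variety calculations}\label{sec:reps}

Fix $n$, and let $f\colon F\to G$ be as in Theorem \ref{thm:extend}. Let $a_1,\dots,a_m$ be a basis of $F$. Note that $H_2(G)=0$, since $H_2(F)=0$. The set $R(G)=\operatorname{Hom}(G,U(n))$ is a compact real algebraic set on which $U(n)$ acts by conjugation. Restriction to $F$ gives an equivariant map
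\[
\pi\colon R(G)\to U(n)^m,
\]
and we want to show that $\pi$ is onto. Write $\one$ for the trivial representation and set $D=mn^2$. The first step is a version of Stallings' theorem for representations.

\begin{lem}\label{lem:local}
The point $\one$ has a conjugation invariant, semialgebraic, open neighborhood $\mathcal N\subset R(G)$ which is a smooth $D$-manifold and which $\pi$ maps diffeomorphically onto an open subset of $U(n)^m$.
\end{lem}

\begin{proof}
Extend $f(a_1),\dots,f(a_m)$ to a generating set of $G$ by elements $x_1,\dots,x_k$. Since $f$ is onto on $H_1$, we may take the $x_j$ to be null-homologous. Write $G=\Phi/H$, where $\Phi$ is free on the $a_i$ and the $x_j$. Since $f$ is injective on $H_1$, the image of $H$ in $H_1(\Phi)$ is exactly the span of the $x_j$. Choose $r_j\in H$ with $r_j\equiv x_j$ modulo $[\Phi,\Phi]$.

Take a finite set of normal generators of $H$ and multiply each by a suitable word in the $r_j$. We find that $H$ is normally generated by $r_1,\dots,r_k$ together with finitely many elements $s_1,\dots,s_l\in H\cap[\Phi,\Phi]$. By Hopf's formula and the vanishing of $H_2(G)$, we have $H\cap[\Phi,\Phi]=[\Phi,H]$. So we can fix an expression for each $s_i$ as a product of commutators $[u,v]^{\pm1}$ with $u\in\Phi$ and $v\in H$.

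Let $\rho\colon\Phi\to U(n)$ satisfy $\rho(r_j)=1$ for all $j$, and suppose that it sends each generator within $\epsilon$ of the identity in the operator norm. Put $\delta=\max_i\|\rho(s_i)-1\|$. For the finitely many $u$ and $v$ in our expressions we have
\[
\|\rho(u)-1\|\le c\,\epsilon,\qquad \|\rho(v)-1\|\le c\,\delta,
\]
with $c$ independent of $\rho$. The second bound holds because $v$ is a fixed product of conjugates of the $r_j^{\pm1}$ and $s_i^{\pm1}$. Unitary matrices satisfy $\|[A,B]-1\|\le2\|A-1\|\,\|B-1\|$. Hence $\delta\le c'\epsilon\delta$ with $c'$ independent of $\rho$, and so $\delta=0$ when $\epsilon$ is small.

Thus near $\one$ the set $R(G)\subset U(n)^{m+k}$ is cut out by the equations $r_j=1$ alone. The derivative of $(r_1,\dots,r_k)$ at $\one$ is the projection onto the $x$-coordinates. By the implicit function theorem, $R(G)$ is near $\one$ the graph of a smooth function of the $a$-coordinates. Take $\mathcal N$ to be the set of representations sending every generator within distance less than $\epsilon$ of the identity, for small $\epsilon$.
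\end{proof}

To pass from $\mathcal N$ to all of $U(n)^m$ we compute a degree. We need the following fact from Smith theory, whose proof is in the Appendix.

\begin{prop}\label{prop:degree}
Let $E=(\bZ/2)^n$ act on a compact polyhedron $Z$ of dimension $D$, trivially on mod 2 homology, and smoothly on a closed connected $D$-manifold $N$. Let $\pi\colon Z\to N$ be equivariant, let $y\in N$ be a fixed point, and let $\zeta\in H_D(Z;\bZ/2)$. Suppose that
\begin{enumerate}
\item $\pi^{-1}(y)$ contains exactly one fixed point $x$;
\item $\pi$ is a local homeomorphism at $x$;
\item $\zeta$ has nonzero image in $H_D(Z,Z\setminus x;\bZ/2)$.
\end{enumerate}
Then $\pi_*\zeta\ne0$. In particular $\pi$ is onto.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:extend}]
Let $Z\subset R(G)$ be the real Zariski closure of $\mathcal N$. It is compact and invariant under conjugation, and $\mathcal N$ is open in it. A semialgebraic set has the same dimension as its Zariski closure \cite[Proposition 2.8.2]{BCR98}, so $\dim Z=D$. A compact real algebraic set can be triangulated, and the sum of the simplices of top dimension is a mod 2 cycle \cite[Proposition 11.3.1]{BCR98}. Let $\zeta\in H_D(Z;\bZ/2)$ be the class of this cycle. Since $Z$ is a $D$-manifold near $\one$, the image of $\zeta$ in $H_D(Z,Z\setminus\one;\bZ/2)$ is nonzero.

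Let $E\subset U(n)$ be the group of diagonal matrices with entries $\pm1$. It acts trivially on the homology of $Z$, because the action extends to the connected group $U(n)$. A matrix which commutes with $E$ is diagonal, so a representation fixed by $E$ factors through $H_1(G)$. Such a representation is determined by its restriction to $F$. Therefore $\one$ is the only fixed point of $E$ in $\pi^{-1}(1,\dots,1)$.

By Lemma \ref{lem:local}, $\pi$ is a local homeomorphism at $\one$. Proposition \ref{prop:degree} now shows that $\pi|_Z$ is onto.
\end{proof}

We turn to links. For a link $L$ in a homology sphere $Y$, define
\[
Q(L)=\pi_1(Y)/\ncl{L}.
\]
Both $Q(L)$ and the quotient of the fundamental group of the $0$-surgery by the meridians are obtained from $\pi_1(Y\setminus L)$ by killing all meridians and longitudes, so they are the same group.

\begin{thm}\label{thm:obstruct}
Let $L$ be an $m$-component link with vanishing linking numbers in a homology sphere $Y$, and suppose that the $0$-surgery on $L$ is $M=\#^mS^1\times S^2$. Let $V$ be a topological homology cobordism which contains a concordance from $L$ to some link. Then every homomorphism $Q(L)\to U(n)$ factors through the natural map $Q(L)\to\pi_1(V)/\ncl{L}$.
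\end{thm}

\begin{proof}
Let $W$ be the exterior of the concordance. By excision and the Mayer--Vietoris sequence, the inclusion of the exterior of $L$ in $W$ is a homology equivalence. Form a space $W'$ by gluing $M$ to $W$ along the exterior of $L$. Then $M\to W'$ is a homology equivalence. Put $G=\pi_1(W')$, which is finitely presented.

Every class in $H_2(M)$ is spherical, so the same is true of $H_2(W')$, and hence $H_2(G)=0$. Thus the map from the free group $F=\pi_1(M)$ to $G$ is 2-connected.

A unitary representation of $Q(L)$ is a representation of $F$ which kills the meridians of $L$. By Theorem \ref{thm:extend} it extends to $G$, and the extension still kills the meridians. The group $G$ is obtained from $\pi_1(W)$ by killing the longitudes of $L$, so its quotient by the meridians is $\pi_1(V)/\ncl{L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Write $Q=F/\ncl{w_1,\dots,w_m}$ with $F$ free of rank $m$. Since $Q$ is perfect, the $w_i$ form a basis of $H_1(F)$. Since $\operatorname{Aut}(F)\to GL_m(\bZ)$ is onto, there is a basis $a_1,\dots,a_m$ of $F$ with $a_i$ homologous to $w_i$. Identify $F$ with the group of the $m$-component unlink $J$ so that the $a_i$ are meridians. Let $C$ and $L$ be given by Theorem \ref{thm:construct}.

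We have $X_0(J)=\natural^mS^2\times D^2$, and the standard disks for $J$ have exterior with fundamental group $F$. So (1) and (2) follow from Proposition \ref{prop:shake}. Note also that $Q(L)=Q$.

For (3), suppose that $L$ is topologically slice in a homology ball $V$. Remove from $V$ a 4-ball which meets each slice disk in a standard subdisk. This leaves a homology cobordism with fundamental group $\pi_1(V)$, in which $L$ is null-homotopic and is concordant to the unlink. By Theorem \ref{thm:obstruct}, every unitary representation of $Q$ factors through the natural map $Q\to\pi_1(V)$. Since $Q$ is residually finite, each nontrivial element of $Q$ survives in some unitary representation. Hence $Q\to\pi_1(V)$ is injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:self}]
A nontrivial residually finite group has a nontrivial unitary representation. By Theorem \ref{thm:obstruct}, so does the fundamental group of any homology cobordism containing a concordance from $L$.
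\end{proof}

\begin{rmk}
Corollary \ref{cor:links} does not need Proposition \ref{prop:degree}. Suppose that $L$ is slice in a contractible manifold, and let $G$ be the group of the exterior of the disks. Then the $w_i$ normally generate $G$, so the composite
\[
Z\xrightarrow{\ \pi\ }U(n)^m\xrightarrow{\ (w_1,\dots,w_m)\ }U(n)^m
\]
takes the value $(1,\dots,1)$ only at $\one$, where it is a local diffeomorphism. The composite therefore has odd degree, and so $\pi$ is onto. But then a nontrivial representation of $Q$ gives a second point in the same fiber.
\end{rmk}

\section{Shake slice knots which are not slice, and some further consequences}\label{sec:knots}

\subsection{The smooth obstruction}

When $m=1$ the free group in Section \ref{sec:reps} is cyclic, and Theorem \ref{thm:obstruct} is vacuous. We use instead the square knot and the following theorem.

\begin{thm}[Proposition 1.7 of \cite{Tau87}]\label{thm:taubes}
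If $\Sigma$ is the Poincar\'e homology sphere, then $\Sigma\#-\Sigma$ does not bound a smooth contractible 4-manifold.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:knots}]
Let $T$ be the right-handed trefoil, let $E_T$ be its exterior, and let $J=T\#-T$. The standard ribbon disk for $J$ has exterior $E_T\times[0,1]$, so the $0$-surgery $M$ on $J$ is the double of $E_T$. Let $c\subset\partial E_T\subset M$ be the curve of slope $1$. It is homologous to the meridian of $J$. Choose $w\in\pi_1(S^3\setminus J)$ mapping to the class of $c$ in $\pi_1(M)$.

Theorem \ref{thm:construct} gives a Mazur manifold $C$ and a knot $K\subset\partial C$ with $X_0(C,K)\cong X_0(J)$, such that the meridian of $K$ is freely homotopic to $c$ in $M$. By Proposition \ref{prop:shake}, $K$ is $0$-shake slice in $C$.

Suppose that $K$ bounds a smooth disk in a smooth contractible manifold, and let $W$ be the exterior of the disk. Then $\partial W=M$ and $W$ has the homology of a circle. The group $\pi_1(W)$ is normally generated by the meridian of $K$, hence by $c$. Attach a 2-handle to $W$ along $c$, with the framing given by the torus $\partial E_T$. The result is a simply connected homology ball, so it is contractible.

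Surgery on a curve in a separating torus, with the framing given by the torus, yields the connected sum of the corresponding Dehn fillings of the two sides. The boundary of our contractible manifold is therefore $S^3_1(T)\#-S^3_1(T)$. Up to orientation $S^3_1(T)$ is the Poincar\'e sphere, so this contradicts Theorem \ref{thm:taubes}.
\end{proof}

\begin{rmk}
We do not know whether this knot is topologically slice in a contractible manifold.
\end{rmk}

\subsection{The topological obstruction}

Over a homotopy circle the exterior of a single disk has first Betti number two, and Theorem \ref{thm:extend} applies again.

\begin{proof}[Proof of Theorem \ref{thm:circle}]
Let $U_1\cup U_2$ be the two component unlink, with meridians $a$ and $b$ generating the free group $F$. Put a dot on $U_2$ and frame $U_1$ by $0$. This describes $X=(S^2\times D^2)\natural(S^1\times B^3)$, and $\pi_1(\partial X)=F$.

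Let $A=\ncl{a}$, and choose a surjection $\theta\colon F\to A_5$ with $\theta(a)\ne1$. Since $A_5$ is simple and nonabelian, $\theta$ maps $[A,A]$ onto $A_5$. So there is a $w\in a[A,A]$ with $\theta(w)=1$. Write
\[
w=\prod_k u_ka^{\epsilon_k}u_k^{-1},\qquad\epsilon_k=\pm1,
\]
and let $n_k$ be the exponent sum of $b$ in $u_k$. The group $A/[A,A]$ is free abelian on the classes of the $b^nab^{-n}$. Hence the sum of the $\epsilon_k$ with $n_k=n$ is $1$ for $n=0$ and is $0$ otherwise.

As in the proof of Theorem \ref{thm:construct}, build a disk $\Delta\subset S^3\setminus U_2$ with boundary $\eta$ representing $w$, using one meridional disk of $U_1$ for each factor. This time place the meridional disks along $U_1$ in order of increasing $n_k$. Push the interior of $\Delta$ slightly into $S^1\times B^3$ and let $C$ be its exterior in $X$. Then $C$ has a diagram in which the unlink $U_2\cup\eta$ is dotted and $U_1$ is $0$-framed.

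Let $z$ be the generator dual to $\Delta$. In the universal cover of $S^3\setminus U_2$, a lift of $U_1$ crosses the translate $b^{-n_k}\Delta$ at the $k$th meridional disk, with sign $\epsilon_k$. So $U_1$ represents the product of the elements $b^{-n_k}z^{\epsilon_k}b^{n_k}$, taken in order of increasing $n_k$, and this product is $z$. Hence $C$ is homotopy equivalent to $S^1$.

As before, $X=X_0(C,K)$ for a null-homologous knot $K\subset\partial C$ with meridian $\eta$. The sphere $S^2\times\{0\}$ generates $H_2(X)$, so $K$ is $0$-shake slice in $C$.

Suppose that $K$ is topologically slice in a manifold $V$ homotopy equivalent to $S^1$, and let $W$ be the exterior of the disk. Since $H_2(V)=0$, the disk induces the Seifert framing, so $\partial W=\partial X$. The exact sequence of $(V,W)$ shows that $H_2(W)=0$ and that $H_1(W)\cong\bZ^2$ is an extension of $H_1(V)$ by the meridian. By duality $H_1(\partial V)\to H_1(V)$ is onto. Therefore $H_1(\partial W)\to H_1(W)$ is onto, and hence an isomorphism.

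Thus $F\to\pi_1(W)$ is 2-connected. Regard $A_5$ as a subgroup of $U(5)$. By Theorem \ref{thm:extend}, $\theta$ extends to $\pi_1(W)$. The extension kills the meridian $w$, so it descends to $\pi_1(V)=\bZ$. This is absurd, since its image contains $A_5$.
\end{proof}

\subsection{Satellite operators}

A pattern $P\subset S^1\times D^2$ acts on a knot $K$ in any homology sphere, by identifying $S^1\times D^2$ with a neighborhood of $K$ using the Seifert framing. For our knots the pattern promised in Corollary \ref{cor:sat} can be read off from the handle diagram.

\begin{proof}[Proof of Corollary \ref{cor:sat}]
Use the notation of the proof of Theorem \ref{thm:construct}, with $m=1$ and $J$ the square knot. Let $S$ be the exterior of the unknot $\eta$ in $S^3$. Then $J\subset S$ is a winding number one pattern. Let $P$ be its mirror image, so that $P(U)$ is a square knot.

The exterior of the pushed in disk $\Delta$ in $B^4$ can be identified with $S\times[0,1]$ so that $S\times\{0\}$ is $S$ and $S\times\{1\}$ is a neighborhood of $K$. The standard longitude of $S$ is a meridian of $\eta$, which is the framing curve of the 2-handle attached along $K$. We saw that this is the Seifert framing. Hence $J\times\{1\}$ is the satellite $P(K)$. The annulus $J\times[0,1]$ and the core of the 2-handle of $C$ form a slice disk for it in $C$.
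\end{proof}

\subsection{Closures of free groups}

We need only two properties of the homology closure $G\to\widehat G$, both from \cite{Cha08}. It is a functor which takes 2-connected homomorphisms between finitely presented groups to isomorphisms. And if $G$ is finitely presented, then $\widehat G$ is the direct limit of a sequence $G=G_0\to G_1\to\cdots$ of 2-connected homomorphisms between finitely presented groups.

\begin{proof}[Proof of Corollary \ref{cor:closure}]
Let $a_1,\dots,a_m$ be a basis of $F$, with $m\ge2$. Choose $w_1,\dots,w_m\in F$ so that $Q=F/\ncl{w_1,\dots,w_m}$ is the binary icosahedral group; this is possible by adding trivial generators to the presentation in the introduction. The endomorphism $a_i\mapsto w_i$ of $F$ is 2-connected, so it induces an automorphism of $\widehat F$.

Suppose that the images of the $a_i$ normally generate $\widehat F$. Applying the automorphism, so do the images of the $w_i$. Then in some group $G_k$ of the direct system, the image of every $a_j$ lies in the normal closure of the images of the $w_i$. A faithful representation $Q\to U(2)$ gives a representation of $F$ which kills all the $w_i$ but not all the $a_j$. By Theorem \ref{thm:extend} it extends to $G_k$, which is a contradiction.
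\end{proof}

\section{Appendix}

Here we prove Proposition \ref{prop:degree}. The argument is a case of Borel's localization theorem, written out because $Z$ need not be a manifold. All coefficients are $\bZ/2$. We write $H^*_E$ for Borel equivariant cohomology, which is a module over the polynomial ring $H^*(BE)$.

\begin{proof}[Proof of Proposition \ref{prop:degree}]
We first define integration over $\zeta$. The Serre spectral sequence for $H^*_E(Z)$ has $E_2$ page $H^*(BE)\otimes H^*(Z)$, and it has no rows above row $D$. There is therefore an $H^*(BE)$-linear edge map
\[
H^{i+D}_E(Z)\to H^i(BE)\otimes H^D(Z).
\]
Composing with evaluation on $\zeta$ gives an $H^*(BE)$-linear map
\[
I\colon H^{i+D}_E(Z)\to H^i(BE).
\]
For $i=0$, the map $I$ passes to ordinary cohomology and evaluates on $\zeta$.

The action is linear near $y$, so there is an equivariant Thom class $\tau\in H^D_E(N,N\setminus y)$. Its image in ordinary cohomology is the generator of $H^D(N)$. We must show that $I(\pi^*\tau)=1$.

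By (2), $x$ is isolated in $\pi^{-1}(y)$, so $\pi^{-1}(y)=\{x\}\sqcup Z_1$ with $Z_1$ compact and invariant. By excision,
\[
H^*_E(Z,Z\setminus\pi^{-1}(y))=H^*_E(Z,Z\setminus x)\oplus H^*_E(Z,Z\setminus Z_1).
\]
Write $\pi^*\tau=\tau_0+\tau_1$ accordingly, and use the same letters for the images of these classes in $H^*_E(Z)$. By (2) and (3), $I(\tau_0)=1$.

By (1), no point of $Z_1$ is fixed. So each point of $Z_1$ has an invariant open neighborhood which maps equivariantly to an orbit $E/E'$ with $E'\ne E$. A nonzero homomorphism $E\to\bZ/2$ which vanishes on $E'$ gives a nonzero class in $H^1(BE)$ whose image in the equivariant cohomology of this neighborhood is zero.

Cover $Z_1$ by finitely many such neighborhoods, let $O$ be their union, and let $e\in H^*(BE)$ be the product of the corresponding classes. Then $e\neq0$, while the image of $e$ in $H^*_E(O)$ is zero. Hence $e$ annihilates
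\[
H^*_E(Z,Z\setminus Z_1)=H^*_E(O,O\setminus Z_1).
\]
It follows that $e\,I(\tau_1)=I(e\,\tau_1)=0$. Since $H^*(BE)$ is a domain, $I(\tau_1)=0$.

Thus $I(\pi^*\tau)=1$, and so $\pi_*\zeta\neq0$. A map which misses a point of $N$ is zero on $H_D$, so $\pi$ is onto.
\end{proof}

\end{document}
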